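\documentclass{amsart}
\usepackage{amssymb}

\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{question}[definition]{Question}
\theoremstyle{plain}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{corollary}[definition]{Corollary}
\newtheorem*{claim}{Claim}

\DeclareMathOperator{\otp}{otp}
\DeclareMathOperator{\cf}{cf}
\DeclareMathOperator{\cl}{cl}
\DeclareMathOperator{\Coll}{Coll}
\newcommand{\B}{\mathbb{B}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\CH}{\mathsf{CH}}
\newcommand{\GCH}{\mathsf{GCH}}
\newcommand{\pol}[1]{\binom{\omega_2}{\omega_1}\to\binom{#1}{\omega_1}}
\newcommand{\bv}[1]{\Vert #1\Vert}

\title{The Consistency Strength of Laver's Partition Relations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{03E02, 03E35, 03E55}

\begin{document}

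\begin{abstract}
We prove that the two-color relations $\omega_2\to(\omega_1\cdot2+1,\eta)^2$ and $\pol{\eta}$ for all $\eta<\omega_2$, together with $\GCH$, are equiconsistent with a Mahlo cardinal. Relations of this kind were first obtained by Laver from a huge cardinal, by way of a saturated ideal on $\omega_1$. The same equiconsistency holds for $\omega_2\to(\omega_1+\omega^2)^2_2$ alone. The proof introduces an iterable class of forcings that add no reals, and a Magidor-style iteration that adds diagonal Namba sequences of any length below $\omega_2$.
\end{abstract}

\maketitle

\section{Introduction}

A basic task of the partition calculus is to determine how long a homogeneous set one can guarantee for colorings of a given cardinal. For two-colorings of the pairs of $\omega_1$ the answer is known. Sierpi\'nski's coloring has no uncountable homogeneous set, while the Baumgartner--Hajnal theorem \cite{BH} provides homogeneous sets of every countable order type. At $\omega_2$ the answer depends on additional axioms. We begin with the notation.

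\begin{definition}
Let $\zeta$ and $\eta$ be ordinals.
\begin{itemize}
\item $\omega_2\to(\zeta,\eta)^2$ means that every $c\colon[\omega_2]^2\to2$ has a $0$-homogeneous set of order type $\zeta$ or a $1$-homogeneous set of order type $\eta$. If $\zeta=\eta$, we write $\omega_2\to(\eta)^2_2$.
\item $\pol{\eta}$ means that every $d\colon\omega_2\times\omega_1\to2$ is constant on a set $B\times X$, where $\otp(B)=\eta$ and $X$ is uncountable.
\end{itemize}
\end{definition}

Under $\CH$, the Erd\H{o}s--Rado theorem gives $\omega_2\to(\omega_1+1)^2_2$, and Hajnal improved $\omega_1+1$ to $\omega_1+n$ for finite $n$ (see \cite{BHT}). Erd\H{o}s and Hajnal \cite[Problem 10]{EH} asked how much further one can go under $\GCH$, and Erd\H{o}s, Hajnal and Rado \cite{EHR} raised the corresponding question for polarized relations. The first answers were negative. Prikry \cite{Prikry} forced the failure of $\pol{\omega}$, and Jensen derived this failure in $L$ from a morass. Rebholz \cite{Rebholz} showed that $\omega_2\to(\omega_1+\omega)^2_2$ fails in $L$ as well. See \cite{KanMorass,HL} for accounts of these results.

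The positive answers came from large cardinals. Starting with a huge cardinal, Laver \cite{Laver} obtained a model of $\CH$ with an $(\aleph_2,\aleph_2,\aleph_0)$-saturated ideal on $\omega_1$. In such a model,
\begin{equation}\label{eq:laver}
\pol{\omega_1}\qquad\text{and}\qquad\omega_2\to(\omega_1\cdot2+1,\eta)^2\ \text{ for all }\eta<\omega_2
\end{equation}
(see also \cite{Kanamori,HL}). The polarized relation was later obtained for all $\eta<\omega_2$, again from a huge cardinal (see the discussion in \cite{Garti}). Foreman and Hajnal \cite{FH} improved $\omega_1\cdot2+1$ to $\omega_1^2+1$ using an $\aleph_1$-dense ideal.

Any saturated ideal on $\omega_1$ yields an inner model with a Woodin cardinal \cite{JS}, so this method cannot work with less. The morass constructions, on the other hand, point only to an inaccessible cardinal. To our knowledge the following question has remained open.

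\begin{question}\label{q:main}
What is the consistency strength of the relations \eqref{eq:laver} together with $\CH$?
\end{question}

We show that it is exactly a Mahlo cardinal.

\begin{theorem}\label{thm:upper}
Suppose that $\GCH$ holds and $\kappa$ is a Mahlo cardinal. There is a forcing extension with no new reals in which $\GCH$ holds, $\kappa=\omega_2$, and for all $\eta<\omega_2$,
\[\pol{\eta}\qquad\text{and}\qquad\omega_2\to(\omega_1\cdot2+1,\eta)^2.\]
\end{theorem}

\begin{theorem}\label{thm:lower}
If $\omega_2\to(\omega_1+\omega^2)^2_2$, or if $\CH$ and $\pol{\omega^2}$ hold, then $\omega_2$ is a Mahlo cardinal in $L$.
\end{theorem}

Thus either relation in \eqref{eq:laver}, taken with $\CH$ or with $\GCH$, is equiconsistent with a Mahlo cardinal. The same is true of $\omega_2\to(\eta)^2_2$ for each of the ordinals $\eta$ from $\omega_1+\omega^2$ to $\omega_1\cdot2+1$ that one may name, such as $\omega_1\cdot 2$. For $\omega_2\to(\omega_1+\omega)^2_2$ we obtain the Mahlo upper bound only. Some restriction on the number of colors is necessary. Laver's model satisfies the polarized relation with countably many colors, and that version implies that $0^\#$ exists (see \cite{DL}).

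Laver's ideal serves to find $\aleph_2$ sets any countably many of which have uncountable intersection. We argue instead that if the sets of one color contain no such family, then the sets of the other color have a covering property. In that case we force a family of the required length, by choosing one ordinal below each of many inaccessible cardinals at the stage when that cardinal is $\omega_2$. These choices are made in the manner of Namba forcing, with supports resembling those of Magidor's iteration of Prikry forcing \cite{Magidor}. The use of Namba forcing in place of measurable cardinals goes back to Shelah \cite[Chapter XI]{Shelah}. Our limit stages are not those of a revised countable support iteration, so we prove the necessary iteration theorems from scratch.

The paper is arranged as follows.
\begin{enumerate}
\item Section \ref{sec:lim} proves Theorem \ref{thm:lower}.
\item Section \ref{sec:pliable} introduces pliable forcing.
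\item Section \ref{sec:filtered} defines filtered iterations and shows that they are pliable.
\item Section \ref{sec:covering} shows that filtered iterations turn the covering property into large intersections.
\item Section \ref{sec:model} constructs the model.
\item Section \ref{sec:main} proves Theorem \ref{thm:upper}.
\item Section \ref{sec:questions} lists some open questions.
\end{enumerate}

We force with complete Boolean algebras, and $\bv{\varphi}$ is the Boolean value of $\varphi$. The phrase ``some generic filter satisfies $\varphi$'' means that $\bv{\varphi}\neq0$. Given a chain of complete subalgebras $\B_\mu$, we write $G_\mu$ for the generic filter on $\B_\mu$, and $\pi_\mu(b)$ for the least element of $\B_\mu$ above $b$. We often use that a forcing which adds no reals adds no countable subsets to a set of size $\aleph_1$.

\section{Limitations}\label{sec:lim}

The ordinary relation in Theorem \ref{thm:lower} reduces to the polarized one.

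\begin{proposition}\label{prop:reduce}
If $\eta$ is countable and $\omega_2\to(\omega_1+\eta)^2_2$, then $\CH$ and $\pol{\eta}$ hold.
\end{proposition}

\begin{proof}
Sierpi\'nski's coloring of the reals gives $\CH$. By \cite[Chapter 6]{Walks}, there is $\rho\colon[\omega_2]^2\to\omega_1$ such that the maps $\rho(\cdot,z)\colon z\to\omega_1$ are countable-to-one, and any two of them differ at only countably many points of their common domain. Given $d\colon\omega_2\times\omega_1\to2$, let $c(x,z)=d(z,\rho(x,z))$ for $x<z$. Suppose that $R\cup B$ is homogeneous for $c$, where $R$ has type $\omega_1$ and lies below the set $B$ of type $\eta$. For all but countably many $x\in R$, the value $\rho(x,z)$ is the same for all $z\in B$. These values form an uncountable set $X$, and $d$ is constant on $B\times X$.
\end{proof}

We need two known facts, and we include their proofs. The first is the failure of the weak Chang conjecture below $0^\#$ (see \cite{DK}).

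\begin{lemma}\label{lem:wcc}
If $0^\#$ does not exist, there are $p\in H(\omega_2)$ and $\ell\colon\omega_1\to\omega_1$ such that $\otp(M\cap\omega_2)<\ell(M\cap\omega_1)$ for every countable $M\prec H(\omega_2)$ with $p\in M$.
\end{lemma}

\begin{proof}
Let $p$ map $\omega_1$ onto $P(\omega_1)\cap L$ if this is possible, and let $p=\emptyset$ otherwise. Suppose that for some $\alpha$, the ordinals $\beta_M=\otp(M\cap\omega_2)$ with $p\in M$ and $M\cap\omega_1=\alpha$ are unbounded in $\omega_1$. Each such $M$ gives an elementary $j_M\colon L_{\beta_M}\to L_{\omega_2}$ with critical point $\alpha$ and $j_M(\alpha)=\omega_1$.

It follows that $\alpha$ is a cardinal of $L$. Hence $\omega_1$ is a limit cardinal of $L$, since its $L$-predecessor would belong to $M$. So we may consider only those $M$ with $\beta_M>(\alpha^+)^L$. By elementarity $(\omega_1^+)^L<\omega_2$, and thus $p$ is onto. The $L$-ultrafilter on $\alpha$ derived from $j_M$ is
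\[U=\{Y\cap\alpha:\alpha\in Y\in p[\alpha]\},\]
which does not depend on $M$. The ultrapower of $L_{\omega_1}$ by $U$ is well-founded, because any countably many functions $f$ lie in a single $L_{\beta_M}$, and there $[f]\mapsto j_M(f)(\alpha)$ preserves membership. So there is an elementary embedding of $L_{\omega_1}$ into a level of $L$ with countable critical point. By Kunen's theorem \cite[Theorem 18.27]{Jech}, $0^\#$ exists.
\end{proof}

The second fact is a form of the usual construction of regressive injections below a non-Mahlo cardinal (compare \cite{HKS}).

\begin{lemma}\label{lem:regressive}
Let $E$ be a set of singular limit ordinals that is closed below its supremum. For every $\gamma\in E$ there is an injection $\phi_\gamma$ on $E\cap(\gamma+1)$ such that $\phi_\gamma(z)\in z^{<\omega}$ for all $z$.
\end{lemma}

\begin{proof}
We use induction on $\gamma$ and always put $\phi_\gamma(\gamma)=\emptyset$. If $\gamma$ is the successor of $\gamma'$ in $E$, let $\phi_\gamma(z)=\langle0\rangle^\frown\phi_{\gamma'}(z)$ for $z<\gamma$. If $\gamma$ is a limit point of $E$, choose an increasing sequence $\langle\gamma_i:i<\theta\rangle$ in $E$ that is cofinal in $\gamma$ and has $\theta<\gamma_0$. Let $\phi_\gamma(z)=\langle i\rangle^\frown\phi_{\gamma_i}(z)$, where $i$ is least with $z\le\gamma_i$.
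\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:lower}]
Assume that $\CH$ holds and $\omega_2$ is not Mahlo in $L$. By Proposition \ref{prop:reduce}, it suffices to refute $\pol{\omega^2}$.

Since $0^\#$ does not exist, we can fix $p$ and $\ell$ as in Lemma \ref{lem:wcc}. Let $E\in L$ be a club in $\omega_2$ consisting of limit ordinals above $\omega_1$ that are singular in $L$. Apply Lemma \ref{lem:regressive} in $L$ to get the functions $\phi_\gamma$. Fix bijections $e_z\colon\omega_1\to z^{<\omega}$ for $z\in E$, and an enumeration $\langle u_\xi:\xi<\omega_1\rangle$ of the countable subsets of $\omega_1^{<\omega}$.

To each function $\phi$ we associate a partial function $\psi_\phi\colon E\to\omega_1^{<\omega}$ by the following recursion.
\begin{itemize}
\item $\psi_\phi(\min E)=\emptyset$.
\item If $z$ is the successor of $w$ in $E$, then $\psi_\phi(z)=\psi_\phi(w)^\frown\langle0\rangle$.
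\item If $z$ is a limit point of $E$ and $\phi(z)\in z^{<\omega}$, let $w<z$ be the least element of $E$ with $\phi(z)\in w^{<\omega}$. Then $\psi_\phi(z)=\psi_\phi(w)^\frown\langle1+e_w^{-1}(\phi(z))\rangle$.
\end{itemize}
If $\phi=\phi_\gamma$, then $\psi_\phi$ is defined on all of $E\cap(\gamma+1)$. It is injective, by induction on the length of its values.

Expand $H(\omega_2)$ by a well-order and by $p$, $E$, $\langle e_z\rangle$ and $\langle\phi_\gamma\rangle$. For $z\in E$, let $M(z,\alpha)$ be the Skolem hull of $\alpha\cup\{z\}$, and let $C_z$ be the club of all $\alpha$ with $M(z,\alpha)\cap\omega_1=\alpha$. If $\alpha\in C_z$ and $y\in E\cap M(z,\alpha)$, then $\alpha\in C_y$. Moreover $M(y,\alpha)\cap y=M(z,\alpha)\cap y$, since both sets are determined by $e_y[\alpha]$.

Fix a limit ordinal $\alpha<\omega_1$. Let $\langle(\phi^n,u^n):n<\omega\rangle$ list all pairs $(\phi,u_\xi)$ where $\phi\in L_{\ell(\alpha)}$ is a function and $\xi<\alpha$. Suppose that $\alpha\in C_z$. Carry out the above recursion for $\phi^n$ on the transitive collapse of $M(z,\alpha)$, using the collapsed versions of $E$ and $\langle e_w\rangle$. Let $t_n(z)$ be the set of $y\le z$ in $E\cap M(z,\alpha)$ whose collapse receives a value in $u^n$. The recursion at $y$ refers only to ordinals up to $y$. Hence
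\[t_n(y)=t_n(z)\cap(y+1)\qquad\text{for all }y\le z\text{ in }E\cap M(z,\alpha).\]

We define $d_\alpha(z)\in2$ by recursion on those $z$ with $\alpha\in C_z$. Look for the least $n$ such that $z\in t_n(z)$ and $d_\alpha$ omits a color on $t_n(z)\cap z$. If there is one, we give $z$ an omitted color and say that $z$ \emph{serves} $n$. Otherwise we let $d_\alpha(z)=0$. Each $n$ is served by at most two elements of $M(z,\alpha)\cap(z+1)$. If $d_\alpha$ is constant on $t_n(z)$, then every element of $t_n(z)$ serves some $n'\le n$. Therefore
\begin{equation}\label{eq:split}
d_\alpha\text{ takes both colors on }t_n(z)\text{ whenever }t_n(z)\text{ is infinite.}
\end{equation}

For $z\in E$ and $\beta<\omega_1$, let $d(z,\beta)=d_\alpha(z)$, where $\alpha=\max(C_z\cap(\beta+1))$. If this intersection is empty, let $d(z,\beta)=0$. We show that $d$ is a counterexample on $E\times\omega_1$.

Let $B\subseteq E$ have order type $\omega^2$. Let $B_k$ be its $k$-th block of type $\omega$, let $\gamma_k=\sup B_k\in E$, and let $B^+=B\cup\{\gamma_k:k<\omega\}$. Choose $\alpha_0\in\bigcap_{z\in B^+}C_z$ so large that $y\in M(z,\alpha_0)$ for all $y\le z$ in $B^+$, and each set $\psi_{\phi_{\gamma_k}}[B_k]$ is $u_\xi$ for some $\xi<\alpha_0$.

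Now let $\beta\ge\alpha_0$. The ordinal $\max(C_z\cap(\beta+1))$ is at least $\alpha_0$ and is a non-increasing function of $z\in B$. So it has a constant value $\alpha$ on $B_k\cup B_{k+1}$ for some $k$. Fix $z\in B_{k+1}$. The model $M(z,\alpha)$ includes $B_k$ and contains $\phi_{\gamma_k}$. By condensation, the collapse of $\phi_{\gamma_k}$ belongs to $L_{\ell(\alpha)}$. Since $\psi_{\phi_{\gamma_k}}$ is injective, $B_k=t_n(z)$ for some $n$. By \eqref{eq:split}, $d(\cdot,\beta)$ is not constant on $B_k$. Thus $d(\cdot,\beta)$ is constant on $B$ for only countably many $\beta$.
\end{proof}

\section{Pliable Forcing}\label{sec:pliable}

In Sections \ref{sec:pliable}--\ref{sec:covering} we assume $\CH$, fix an inaccessible cardinal $\kappa$, and write $H=V_\kappa$. All Boolean algebras belong to $H$. These assumptions are preserved by such an algebra if it adds no reals. We then use the same definitions in the extension, with $H[G]$ in place of $H$.

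Our class of forcings is modeled on Jensen's subcomplete forcings \cite{Jensen} and their variant in \cite{FS}. There, a generic filter over a countable model can be copied into the actual generic filter if one is allowed to change the embedding of the model. We need some control over the new embedding. This is provided by a notion of largeness which plays the role of the large subtrees of \cite{RS} and \cite[Chapter XI]{Shelah}.

\begin{definition}
We call a nonempty preorder \emph{directed} if each of its subsets of size at most $\aleph_1$ has an upper bound.
\begin{enumerate}
\item A \emph{gauge} is a function $m$ that assigns an element $m(D,s)\in D$ to each directed $D\in H$ and each $s\in H$.
\item An \emph{embedding} is an elementary map $\sigma\colon N\to H$, where $N$ is countable and transitive. It \emph{dominates} $m$ if for all $D,s$ in its range with $D$ directed, its range contains some $d\in D$ with $d\ge m(D,s)$.
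\item A set $\Sigma$ of embeddings with a common domain $N$ is \emph{large} if every gauge is dominated by a member of $\Sigma$. Otherwise it is \emph{small}.
\item $\Sigma$ \emph{fixes} $x\in H$ if there is $\bar x\in N$ with $\sigma(\bar x)=x$ for all $\sigma\in\Sigma$.
\end{enumerate}
\end{definition}

A bar always denotes such a common preimage, or an element of $N$. We fix an enumeration $\langle a_k:k<\omega\rangle$ of $N$ and write $\sigma|k=\langle\sigma(a_i):i<k\rangle$. We say that $\sigma$ \emph{extends} $u$ if $u=\sigma|k$ for some $k$. Let $T_\Sigma=\{\sigma|k:\sigma\in\Sigma,\ k<\omega\}$.

\begin{lemma}\label{lem:large}
Every $x\in H$ is fixed by a large set. Moreover, if $\Sigma$ is large, then the following hold.
\begin{enumerate}
\item $\Sigma$ is not a union of $\aleph_1$ small sets.
\item For each $a\in N$, the value $\sigma(a)$ is constant on a large subset of $\Sigma$.
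\item For each gauge $m$ there are a large $\Sigma'\subseteq\Sigma$ and $t\colon N^2\to N$ such that $\sigma(t(D,s))\ge m(\sigma(D),\sigma(s))$ whenever $\sigma\in\Sigma'$, $s\in N$ and $D$ is directed in $N$.
\item If $\Sigma$ fixes a directed $D$ and $d\in D$, then a large subset of $\Sigma$ fixes some $d'\ge d$.
\end{enumerate}
\end{lemma}

\begin{proof}
Any $\aleph_1$ gauges have a pointwise upper bound, which gives (1). By $\CH$ there are only $\aleph_1$ pairs $(N,\bar x)$. So if $x$ were fixed by no large set, there would be a gauge dominated by no embedding with $x$ in its range. A countable elementary submodel of $H$ that contains $x$ and is closed under this gauge shows that this is impossible.

For (2), suppose that $m_v$ witnesses the smallness of $\{\sigma\in\Sigma:\sigma(a)=v\}$ for each $v\in H$. Take a gauge $m$ with $m(D,(v,s))=m_v(D,s)$. If $\sigma\in\Sigma$ dominates $m$, then it dominates $m_{\sigma(a)}$, a contradiction.

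For (3), the members of $\Sigma$ that do not dominate $m$ form a small set. Each of the others has a suitable $t$, and there are only $\aleph_1$ possibilities for $t$. Now apply (1). Finally, (4) follows from (3) and (2).
\end{proof}

In any generic extension, $\cl(\Sigma)$ denotes the set of all $\sigma\colon N\to H$ such that $\sigma|k\in T_\Sigma$ for every $k$. These maps are elementary. Suppose that $\Sigma$ fixes $\B$, that $g\subseteq\bar\B$ is generic over $N$, and that $G\subseteq\B$ is generic over $V$. In $V[G]$, let
\[\Sigma[g,G]=\{\sigma\in\cl(\Sigma):\sigma[g]\subseteq G\}.\]
We identify each member of this set with its lift to an embedding $N[g]\to H[G]$.

\begin{definition}
$\B$ is \emph{pliable} if there is $x\in H$, called a \emph{parameter} for $\B$, with the following property. Whenever $\Sigma$ is large and fixes $\B$ and $x$, and $g\subseteq\bar\B$ is generic over $N$, some generic $G\subseteq\B$ satisfies $\Sigma[g,G]\neq\emptyset$.
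\end{definition}

\begin{lemma}\label{lem:basic}
Pliable algebras add no reals. An algebra with a countably closed dense subset is pliable. Restrictions of pliable algebras to a nonzero element, and lottery sums of pliable algebras, are pliable.
\end{lemma}

\begin{proof}
Let $b\neq0$ and let $\dot r$ be a name for a real. Take a large $\Sigma$ that fixes $\B$, its parameter, $b$ and $\dot r$, and take $g$ containing $\bar b$. If $\Sigma[g,G]\ne\emptyset$, then $b\in G$ and $\dot r^G\in N[g]\subseteq V$.

In the countably closed case, let the parameter be the dense set. Then $\sigma[g]$ has a nonzero lower bound for every $\sigma\in\Sigma$. The statement about restrictions is immediate. For a lottery sum, let the parameter be the family of summands together with their parameters, and use Lemma \ref{lem:large}(2) to fix the summand chosen by $g$.
\end{proof}

The next lemma allows us to replace ``nonempty'' by ``large''.

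\begin{lemma}\label{lem:improve}
Suppose that $\B$ adds no reals and that $\Sigma$ is large and fixes $\B$. There is a large $\Sigma'\subseteq\Sigma$ for which the following is forced: for every $g$, if $\Sigma'[g,G]\ne\emptyset$, then $\Sigma[g,G]$ is large in $V[G]$.
\end{lemma}

\begin{proof}
In $V[G]$ there are only $\aleph_1$ filters $g$. So there is a gauge that is dominated by no member of any small set $\Sigma[g,G]$. Let $\dot m$ be a name for it.

For a name $\dot D\in H$ for a directed set, let $D^*$ be the set of names of sufficiently bounded rank for elements of $\dot D$, ordered by the forced order. This set is directed, and it is definable in $H$ from $\dot D$ and $\B$. Choose a gauge $m_0$ in $V$ such that $m_0(D^*,(\dot D,\dot s))$ is a name for $\dot m(\dot D,\dot s)$. Let $\Sigma'$ and $t$ be given by Lemma \ref{lem:large}(3) for $m_0$. Each inequality stated there involves finitely many values of $\sigma$, so it also holds for all $\sigma\in\cl(\Sigma')$. Hence the lift of any $\sigma\in\Sigma'[g,G]$ dominates $\dot m^G$, and $\Sigma[g,G]$ cannot be small.
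\end{proof}

\begin{corollary}\label{cor:twostep}
In the definition of pliability we may require $\Sigma[g,G]$ to be large. If $\B$ is pliable and forces that $\dot{\mathbb{Q}}$ is pliable, then $\B*\dot{\mathbb{Q}}$ is pliable.
\end{corollary}

\begin{proof}
The first statement follows from Lemma \ref{lem:improve}. For the second, let the parameter consist of $\B$, $\dot{\mathbb{Q}}$, a parameter for $\B$, and a name for a parameter for $\dot{\mathbb{Q}}$. Given $g_0*g_1$, find $G_0$ such that $\Sigma_0=\Sigma[g_0,G_0]$ is large. Then find $G_1$ such that $\Sigma_0[g_1,G_1]$ is nonempty. The restriction to $N$ of any member of this set lies in $\Sigma[g_0*g_1,G_0*G_1]$.
\end{proof}

\begin{lemma}\label{lem:inacc}
Let $\lambda<\kappa$ be inaccessible. Let $\langle\B_\xi:\xi<\lambda\rangle$ be a chain of complete subalgebras of size less than $\lambda$, where $\B_0$ is trivial and all quotients $\B_{\xi'}/G_\xi$ are pliable. If $\B=\bigcup_{\xi<\lambda}\B_\xi$ is $\lambda$-c.c., then $\B$ is pliable.
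\end{lemma}

\begin{proof}
The parameter consists of the chain and of names for parameters for the quotients. Suppose that $\Sigma[g,G]$ is forced to be empty. In $V[G]$, let $T_G$ be the tree of all $u\in T_\Sigma$ such that $u(k)\in G$ whenever $k<|u|$ and $a_k\in g$. This tree has no infinite branch, so it has a rank function $\rho$. For $u\in T_\Sigma$, use the chain condition to find $f(u)<\lambda$ such that $\B_{f(u)}$ contains these elements $u(k)$, and $G_{f(u)}$ determines $\rho(u)$ whenever $u\in T_G$.

Say that $u$ is \emph{alive} in $V[G_\xi]$ if, for some $\bar\xi\in N$, the following set is large: the set of lifts of those $\sigma\in\cl(\Sigma)$ that extend $u$, send $\bar\xi$ to $\xi$, and map $g\cap\bar\B_{\bar\xi}$ into $G_\xi$. If moreover $\xi\geq f(u)$, then $G_\xi$ forces $u\in T_G$ and determines $\rho(u)$. The empty sequence is alive in $V$.

Suppose that $u$ is alive in $V[G_\xi]$. There $\lambda$ is directed. By Lemma \ref{lem:large}, we can shrink the witnessing set so that its members extend a common $u'\supsetneq u$ and it fixes some $\xi'\ge\max(\xi,f(u'))$. By Corollary \ref{cor:twostep}, $u'$ is alive in $V[G_{\xi'}]$ for some generic $G_{\xi'}\supseteq G_\xi$.

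Consider now the ordinals that some generic filter makes equal to $\rho(u)$, for some $u$ alive in $V[G_\xi]$ with $\xi\ge f(u)$. The previous paragraph shows that there is such an ordinal and that there is no least one. This is a contradiction.
\end{proof}

\section{Filtered Iterations}\label{sec:filtered}

Let $\eta<\omega_2$. Consider a chain $\langle\B_\nu:\nu\le\eta\rangle$ with $\B_0$ trivial, together with $\B_\nu$-names $\dot F_\nu$ for proper filters on $\B_{\nu+1}/G_\nu$ that are closed under infima of $\aleph_1$ elements.

Let $D$ be the set of sequences $h=\langle h_\iota:\iota<\eta\rangle$ such that $h_\iota\in\B_{\iota+1}$ and $\B_\iota$ forces $h_\iota/G_\iota\in\dot F_\iota$. We write $h'\succeq h$ if $h'_\iota\le h_\iota$ for all $\iota$. Under this order $D$ is directed. For $\mu\le\nu$ and $b\in\B_\nu$, let
\[h[\mu,\nu)=\bigwedge_{\mu\le\iota<\nu}h_\iota,\qquad\pi^+_\mu(b)=\bigwedge_{h\in D}\pi_\mu\big(b\wedge h[\mu,\nu)\big).\]
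We call $b$ \emph{positive} if $\pi_0^+(b)=1$, that is, if $b$ meets every $h[0,\nu)$.

For a limit ordinal $\nu$, a \emph{thread} is a sequence $p=\langle p_\mu:\mu<\nu\rangle$ of nonzero elements $p_\mu\in\B_\mu$ such that $p_\mu=\pi_\mu(p_{\mu'})$ for $\mu\le\mu'$. It is \emph{pure from $\mu_0$} if $p_\mu=\pi_\mu^+(p_{\mu'})$ whenever $\mu_0\le\mu\le\mu'<\nu$.

\begin{definition}
Such a chain is a \emph{filtered iteration} if each $\B_{\nu+1}/G_\nu$ is forced to be pliable and, for limit $\nu$, $\B_\nu$ is the completion of the following set of threads, ordered coordinatewise.
\begin{enumerate}
\item If $\cf(\nu)=\omega$, we take all threads that are pure from some point.
\item If $\cf(\nu)=\omega_1$, we take all threads $p$ for which there are $\mu<\nu$ and $h\in D$ with $p_{\mu'}=p_\mu\wedge h[\mu,\mu')$ for all $\mu'\ge\mu$.
\end{enumerate}
We call these threads \emph{conditions}.
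\end{definition}

The definition of $\B_\nu$ involves only the earlier stages, so filtered iterations can be built by recursion. If all the filters are $\{1\}$, we recover countable support iteration.

\begin{lemma}\label{lem:facts}
In a filtered iteration, the following hold for $\mu\le\mu'\le\nu\le\eta$.
\begin{enumerate}
\item $\B_\mu$ is a complete subalgebra of $\B_\nu$, and $\pi_\mu(h[\mu,\nu))=1$ for all $h\in D$.
\item For $b\in\B_\nu$, the infimum defining $\pi^+_\mu(b)$ is attained by all sufficiently large $h$. Moreover, $\pi_\mu^+(\pi^+_{\mu'}(b))=\pi^+_\mu(b)$.
\item If $\nu$ is a limit, every condition $p$ is the infimum of its coordinates and is pure from some point. If it is pure from $\mu$, then $\pi^+_\mu(p)=p_\mu$. For each $h\in D$, it is forced that $h[\iota,\nu)\in G_\nu$ for some $\iota<\nu$.
\item If $\B_\mu$ adds no reals, then in $V[G_\mu]$ the quotients $\B_{\mu'}/G_\mu$ form a filtered iteration. Every member of its directed set is induced by a member of $D$, and $b/G_\mu$ is positive if and only if $\pi_\mu^+(b)\in G_\mu$.
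\end{enumerate}
\end{lemma}

\begin{proof}
We use induction on $\nu$. At successor stages, (1) holds because the filters are proper. Note that (1) makes $\pi^+_\mu(b)$ independent of the choice of $\nu$ with $b\in\B_\nu$.

Let $\nu$ be a limit. By (1) below $\nu$, conditions of the second kind are pure from some point, and each $b\in\B_\mu$ determines an eventually constant thread that is a condition. If $0\ne b\le p_\mu$ with $b\in\B_\mu$, then meeting $p$ with $b$ gives a condition. So $\B_\mu$ is a complete subalgebra and $\pi_\mu(p)=p_\mu$. A condition that is below every $p_\mu$ is coordinatewise below $p$. Finally, suppose that $p$ is pure from $\mu$ and $h\in D$. The sequence $\langle p_{\mu'}\wedge h[\mu,\mu'):\mu\le\mu'<\nu\rangle$ determines a condition that lies below $p\wedge h[\mu,\nu)$ and has $\mu$-th coordinate $p_\mu$. This proves (1) and (3).

For (2), choose a maximal antichain in $\B_\mu$ below $\neg\pi_\mu^+(b)$, each of whose elements is disjoint from $b\wedge h[\mu,\nu)$ for some $h$. Mixing these $h$ on the coordinates $\iota\ge\mu$ gives one that attains the infimum, and so does every larger one. For the second statement, apply the identity
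\[\pi_\mu\big(b\wedge h[\mu,\nu)\big)=\pi_\mu\Big(h[\mu,\mu')\wedge\pi_{\mu'}\big(b\wedge h[\mu',\nu)\big)\Big)\]
to an $h$ that attains all three infima.

Item (4) is the usual factor lemma. A $\B_\mu$-name for an element of $\B_{\mu'}/G_\mu$ corresponds to a unique element of $\B_{\mu'}$. This correspondence commutes with the projections, and it gives the statements about $D$ and about positivity. The cofinalities of ordinals up to $\eta$ do not change. Given a name for a condition of the quotient iteration, choose $a\in G_\mu$ that decides the ordinal witnessing that it is a condition. The corresponding sequence of elements below $a$ is a condition in $V$. So the conditions of $V$ map onto those of the quotient iteration, and this map induces an isomorphism of $\B_\nu/G_\mu$ with the limit computed in $V[G_\mu]$.
\end{proof}

\begin{lemma}\label{lem:fusion}
Let $\mu_0<\mu_1<\cdots$ have supremum $\nu\le\eta$. Suppose that $0\ne b_n\in\B_{\mu_n}$ and $\pi_{\mu_n}(b_{n+1})=b_n$ for all $n$, and that $\pi^+_{\mu_n}(b_{n+1})=b_n$ for all $n\ge n_0$. Then the $b_n$ have a nonzero lower bound in $\B_\nu$.
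\end{lemma}

\begin{proof}
For $\mu_{n_0}\le\mu<\nu$, let $q_\mu=\pi_\mu^+(b_n)$ for any $n$ with $\mu_n\ge\mu$. By Lemma \ref{lem:facts}(2), this does not depend on $n$, and $q_\mu=\pi^+_\mu(q_{\mu'})$ for $\mu\le\mu'$. There are at most $\aleph_1$ pairs $(\mu,\mu')$, so a single $h$ attains all of these infima. Then $p_\mu=q_\mu\wedge h[\mu_{n_0},\mu)$ determines a thread that is pure from $\mu_{n_0}$ and lies below every $b_n$.
\end{proof}

The next two limit arguments share the following setting. The ordinal $\nu$ is a limit. The large set $\Sigma$ fixes $\nu$, the iteration, a surjection of $\omega_1$ onto $\eta$, and a sequence of names for parameters for the quotients $\B_{\mu'}/G_\mu$ with $\mu\le\mu'<\nu$. Because of the surjection, all $\sigma\in\cl(\Sigma)$ agree on the ordinals below $\bar\nu$. Choose $0=\bar\mu_0<\bar\mu_1<\cdots$ cofinal in $\bar\nu$. Let $\mu_n$ be the common image of $\bar\mu_n$, and let $\nu^*=\sup_n\mu_n$. Thus $\nu^*=\nu$ if $\cf(\nu)=\omega$, and $\nu^*<\nu$ otherwise. We write $G^n$ for $G_{\mu_n}$ and $g^n$ for $g\cap\bar\B_{\bar\mu_n}$.

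\begin{lemma}\label{lem:closing}
In this setting, suppose that a nonzero $b\in\B_{\nu^*}$ forces that $\dot\sigma\in\cl(\Sigma)$, that $\dot g\subseteq\bar\B_{\bar\nu}$ is generic over $N$, and that $\dot\sigma[\dot g^n]\subseteq G^n$ for all $n$. Then some nonzero $b'\le b$ in $\B_\nu$ forces $\dot\sigma\in\Sigma[\dot g,G_\nu]$.
\end{lemma}

\begin{proof}
It is enough to ensure that every condition $\bar p\in\dot g$ is mapped into $G_\nu$. The coordinates of $\dot\sigma(\bar p)$ below $\nu^*$ are forced by $b$ into the generic filter. If $\nu^*=\nu$, then $b'=b$ works by Lemma \ref{lem:facts}(3).

Suppose that $\cf(\nu)=\omega_1$. In $V[G_{\nu^*}]$, the countably many sequences $\dot\sigma(\bar d)$ with $\bar d\in\bar D$ have an upper bound in the directed set of the quotient iteration. Let $h\in D$ be forced by $b$ to induce such a bound, and let $b'=b\wedge h[\nu^*,\nu)$. Each $\dot\sigma(\bar p)$ is the meet of one of its coordinates below $\nu^*$ with $\dot\sigma(\bar d)[\mu,\nu)$, for some $\bar d$ and some $\mu<\nu^*$. So $b'$ forces it into $G_\nu$.
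\end{proof}

\begin{theorem}\label{thm:filtered}
In a filtered iteration, every quotient $\B_\nu/G_\mu$ is pliable.
\end{theorem}

\begin{proof}
We use induction on $\nu$. The successor step is Corollary \ref{cor:twostep}. Let $\nu$ be a limit. By Lemma \ref{lem:facts}(4), we may assume that $\mu=0$. Let $\Sigma$ be as in the setting above, let $g\subseteq\bar\B_{\bar\nu}$ be generic over $N$, and write $T=T_\Sigma$.

We will determine the new embedding in $\omega$ steps. The difficulty is that almost every step must have a positive Boolean value. To achieve this, we keep certain values of the embedding free to move upward in $D$.

In $V[G^n]$, write $h'\succeq_nh$ if $h'_\iota/G^n\le h_\iota/G^n$ for all $\iota\ge\mu_n$. Let $u\in T$, let $\tau=\langle\bar d_k:k<\omega\rangle$ be a sequence in $\bar D$, and let $f\colon T\to D$ be a function in $V$. Define $\Sigma_n(u,\tau,f)$ to be the set of all $\sigma\in\Sigma[g^n,G^n]$ that extend $u$ and satisfy
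\[\sigma(\bar d_k)\succeq_nf(\sigma|k)\qquad\text{for all }k\ge|u|.\]

\begin{claim}
There is $f^*\colon T\to D$ for which the following is forced, for all $n$, $u$ and $\tau$: if $\Sigma_n(u,\tau,f^*)$ is large, then $\Sigma_n(u,\tau,f)$ is large for every $f$.
\end{claim}

\begin{proof}
Fix $n$, $u$ and $\tau$. By mixing over an antichain of $\B_{\mu_n}$, we find $f_{n,u,\tau}$ such that $\Sigma_n(u,\tau,f_{n,u,\tau})$ is forced to be small whenever $\Sigma_n(u,\tau,f)$ is small for some $f$. For $v\in T$, let $f^*(v)$ be an upper bound of the $\aleph_1$ elements $f_{n,u,\tau}(v)$ with $u\subseteq v$. Then $\Sigma_n(u,\tau,f^*)\subseteq\Sigma_n(u,\tau,f_{n,u,\tau})$.
\end{proof}

Apply Lemma \ref{lem:large}(3) to a gauge with $m(D,v)=f^*(v)$ for $v\in T$. This gives $\tau$ such that $\Sigma_0(\emptyset,\tau,f^*)$ is large. By Lemma \ref{lem:facts}(3) in $N$, there are $n_0<n_1<\cdots$ with $\bar d_k[\bar\mu_{n_k},\bar\nu)\in g$. Let $k(n)=k$ for $n_k\le n<n_{k+1}$, and let $k(n)=0$ for $n<n_0$.

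We construct $b_n\in\B_{\mu_n}$ and names $\dot u_n$ for an increasing sequence in $T$ with $|\dot u_n|=k(n)$, such that $b_n$ forces $\Sigma_n(\dot u_n,\tau,f^*)$ to be large. Start with $b_0=1$ and $\dot u_0=\emptyset$. Given $b_n$ and $\dot u_n$, let
\[b_{n+1}=b_n\wedge\bv{\Sigma_{n+1}(\dot u_n,\tau,f^*)\text{ is large}},\]
and choose $\dot u_{n+1}$ by Lemma \ref{lem:large}(2).

We check the hypotheses of Lemma \ref{lem:fusion}. Work in $V[G^n]$ with $b_n\in G^n$, and let $u$ be the value of $\dot u_n$. Given $h\in D$, take $f$ pointwise above $f^*$ with $f(u)\succeq h$. By the Claim, $\Sigma'=\Sigma_n(u,\tau,f)$ is large. By the induction hypothesis and Corollary \ref{cor:twostep}, some generic $G^{n+1}\supseteq G^n$ makes $\Sigma'[g^{n+1},G^{n+1}]$ large.

Each requirement in the definition of $\Sigma'$ concerns finitely many values of $\sigma$. Hence this large set is contained in $\Sigma_{n+1}(u,\tau,f^*)$, and $b_{n+1}\in G^{n+1}$. Suppose also that $n\ge n_0$. Any $\sigma$ in this large set satisfies $\sigma(\bar d_{k(n)})\succeq_nh$, and it maps the element $\bar d_{k(n)}[\bar\mu_n,\bar\mu_{n+1})$ of $g^{n+1}$ into $G^{n+1}$. Therefore $h[\mu_n,\mu_{n+1})\in G^{n+1}$. As $h$ was arbitrary, we conclude that $\pi_{\mu_n}(b_{n+1})=b_n$ for all $n$, and $\pi^+_{\mu_n}(b_{n+1})=b_n$ for $n\ge n_0$.

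Let $b\in\B_{\nu^*}$ be a nonzero lower bound of the $b_n$. It forces that the $\dot u_n$ determine a map $\dot\sigma\in\cl(\Sigma)$. For $m\ge n$, the sequence $\dot u_m$ is extended by an embedding that maps $g^n$ into $G^n$. Hence $\dot\sigma[g^n]\subseteq G^n$ for all $n$, and Lemma \ref{lem:closing} completes the proof.
\end{proof}

\section{Adding Sets with Large Intersection}\label{sec:covering}

Fix a filtered iteration of length $\eta$.

\begin{definition}
A \emph{covering sequence} is a sequence $\langle\dot Y_\iota:\iota<\eta\rangle$, where $\dot Y_\iota$ is a $\B_{\iota+1}$-name for a subset of $\omega_1$, such that $\B_\iota$ forces the following. For every $q\in\B_{\iota+1}/G_\iota$ that meets all members of $\dot F_\iota$, there is a countable set $Q$ of nonzero elements below $q$ such that, for all but countably many $\alpha<\omega_1$, some member of $Q$ forces $\alpha\in\dot Y_\iota$.
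\end{definition}

The aim of this section is the following result.

\begin{proposition}\label{prop:covering}
Let $\langle\dot Y_\iota:\iota<\eta\rangle$ be a covering sequence, let $I\subseteq\eta$ be countable, and let $b\in\B_\eta$ be positive. Then $b\wedge\bv{\alpha\in\bigcap_{\iota\in I}\dot Y_\iota}\ne0$ for uncountably many $\alpha$.
\end{proposition}

The proof uses a Prikry-type lemma.

\begin{lemma}\label{lem:prikry}
Let $\nu$ be a limit, let $b\in\B_\nu$ be positive, and let $O\subseteq\B_\nu\setminus\{0\}$ be open and dense. There are a positive $b'\le b$, an ordinal $\mu<\nu$ and an antichain $A\subseteq\B_\mu$ such that $b'\le\bigvee A$ and $a\wedge b'\in O$ for every $a\in A$.
\end{lemma}

\begin{proof}
For $\mu<\nu$, let $S_\mu$ be the set of conditions in $O$ that lie below $b$ and are pure from $\mu$. Let $s_\mu=\bigvee\{p_\mu:p\in S_\mu\}$.

Suppose that no $s_\mu$ is positive. Then a single $h$ satisfies $s_\mu\wedge h[0,\mu)=0$ for all $\mu$. Take a condition $p\in O$ below $b\wedge h[0,\nu)$, and $\mu$ with $p\in S_\mu$. Then $p_\mu\le s_\mu\wedge h[0,\mu)$, a contradiction.

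So fix $\mu$ with $s_\mu$ positive. Choose an antichain $A\subseteq\B_\mu$ with supremum $s_\mu$, and conditions $p^a\in S_\mu$ with $a\le p^a_\mu$ for $a\in A$. Let $b'=\bigvee_{a\in A}(a\wedge p^a)$. Then $\pi_\mu^+(b')=s_\mu$, so $b'$ is positive by Lemma \ref{lem:facts}(2).
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:covering}]
Let $x$ consist of the iteration, the covering sequence, a surjection of $\omega_1$ onto $\eta$, and names for parameters for all the quotients. We prove the following statement by induction on $\nu\le\eta$, for all filtered iterations and all their quotients at once.

\begin{claim}
Suppose that $\Sigma$ is large and fixes $x$, $\nu$ and a positive $b\in\B_\nu$. Let $\alpha=\omega_1^N$, and let $I_\Sigma$ be the set of ordinals below $\eta$ in the range of the members of $\Sigma$. Then the following statement has a positive Boolean value in $\B_\nu$:
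\begin{quote}
there is a filter $g\subseteq\bar\B_{\bar\nu}$, generic over $N$ and containing $\bar b$, such that $\Sigma[g,G_\nu]$ is large; and $\alpha\in\dot Y_\iota$ for all $\iota\in I_\Sigma\cap\nu$.
\end{quote}
\end{claim}

The proposition follows by taking $\nu=\eta$ and a large set that also fixes $I$ and a given countable ordinal. For then $I\subseteq I_\Sigma$, $\alpha$ is above that ordinal, and the quoted statement implies $b\in G_\eta$.

For each $\nu$ it suffices to prove the weaker assertion in which ``positive'' becomes ``nonzero'' and ``large'' becomes ``nonempty'' in the conclusion. Indeed, let $h\in D$. Shrink $\Sigma$ to fix some $d\succeq h$, and shrink it again by Lemma \ref{lem:improve}, which applies by Theorem \ref{thm:filtered}. The weaker assertion for the positive element $b\wedge d[0,\nu)$ then shows that the Boolean value in the Claim meets $h[0,\nu)$.

The case $\nu=0$ is trivial. Let $\nu=\mu+1$. Apply the induction hypothesis to the positive element $\pi_\mu^+(b)$, obtaining $g_\mu$ and $G_\mu$. In $V[G_\mu]$, the element $b/G_\mu$ meets every member of $F_\mu$. By elementarity, $N[g_\mu]$ contains a set $\bar Q$ as in the definition of a covering sequence for $\bar b/g_\mu$, together with a countable ordinal that bounds the exceptions. This bound is less than $\alpha$.

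Shrink $\Sigma[g_\mu,G_\mu]$ so that $\bar Q$ and an enumeration of it have constant images. Then each $\bar q\in\bar Q$ has a constant image, and one of these images forces $\alpha\in\dot Y_\mu$. Extend $g_\mu$ to a generic $g$ containing the corresponding $\bar q$, and apply the pliability of $\B_\nu/G_\mu$.

Now let $\nu$ be a limit, and use the setting of Lemma \ref{lem:closing}. Let $\langle O_n:n<\omega\rangle$ list the open dense subsets of $\bar\B_{\bar\nu}\setminus\{0\}$ that lie in $N$. We choose, in $V[G^n]$, a filter $g^n\subseteq\bar\B_{\bar\mu_n}$ generic over $N$, a sequence $u_n\in T_\Sigma$ of length $n$, and an element $\bar c_n\in\bar\B_{\bar\nu}$. The $g^n$ and $u_n$ will increase, the $\bar c_n$ will decrease from $\bar c_0=\bar b$, and the following will hold.
\begin{enumerate}
\item[(a)] The members of $\Sigma[g^n,G^n]$ that extend $u_n$ form a large set.
\item[(b)] $\pi^+_{\bar\mu_n}(\bar c_n)\in g^n$.
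\item[(c)] $\alpha\in Y_\iota$ for all $\iota\in I_\Sigma\cap\mu_n$.
\end{enumerate}

Given these objects, apply Lemma \ref{lem:prikry} in $N[g^n]$ to $\bar c_n/g^n$ and the image of $O_n$ in the quotient. Let $\bar c_{n+1}\le\bar c_n$ represent the resulting positive element. Then $\pi^+_{\bar\mu_{n+1}}(\bar c_{n+1})/g^n$ is positive. Shrink the set in (a) so that this element has a constant image, and apply the induction hypothesis to $\B_{\mu_{n+1}}/G^n$. Together with Lemma \ref{lem:large}(2), it shows that the existence of suitable $g^{n+1}$ and $u_{n+1}$ has a positive Boolean value in that quotient.

Making these choices with names, we obtain $b_n\in\B_{\mu_n}$ that force the first $n$ steps to succeed and satisfy $\pi_{\mu_n}(b_{n+1})=\pi^+_{\mu_n}(b_{n+1})=b_n$. By Lemma \ref{lem:fusion}, a nonzero element of $\B_{\nu^*}$ forces all the steps to succeed. Work in an extension by a generic filter containing it.

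The $u_n$ determine a map $\sigma\in\cl(\Sigma)$ with $\sigma[g^n]\subseteq G^n$ for all $n$. Let $g$ be the filter generated by the $\bar c_n$ and the $g^n$. It is proper by (b). To see that it meets $O_n$, let $\bar\mu$ and $A$ be the ordinal and the antichain obtained at step $n$. Take $m>n$ with $\bar\mu_m\ge\bar\mu$. By (b), $g^m/g^n$ contains $\bigvee A$, and so it contains some $a\in A$. The meet of $a$ with $\bar c_{n+1}$ agrees modulo $g^n$ with a member of $O_n$, which therefore belongs to $g$. Thus $g$ is generic over $N$. Lemma \ref{lem:closing} and (c) now give the weaker assertion for $\nu$.
\end{proof}

\section{The Model}\label{sec:model}

Assume that $\GCH$ holds in $V$ and that $\kappa$ is Mahlo. We define a chain $\langle\PP_\gamma:\gamma\le\kappa\rangle$. Call a limit ordinal $\gamma$ \emph{open} if, in $V$, it is neither inaccessible nor of cofinality $\omega_1$.
\begin{enumerate}
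\item $\PP_0$ is trivial, and $\PP_{\xi+1}$ is the completion of $\PP_\xi*\dot\Coll(\omega_1,\omega_2)$.
\item At limit ordinals that are not open, we take the completion of the direct limit.
\item At an open $\gamma$, we take the lottery sum of all admissible limits, up to isomorphism.
\end{enumerate}
Here a \emph{limit} is a complete Boolean algebra $\B$ together with complete homomorphisms $\PP_\xi\to\B$ for $\xi<\gamma$ that extend one another. They need not be injective. Let $\chi_\gamma=|\gamma|+\sup_{\xi<\gamma}|\PP_\xi|$. The limit is \emph{admissible} if $|\B|<\beth_\omega(\chi_\gamma)$ and $\B$ forces that $\B/G_\xi$ is pliable in $V[G_\xi]$ for every $\xi<\gamma$. Each $\PP_\xi$ maps diagonally into the lottery sum.

The purpose of (3) is the following absorption property.

\begin{lemma}\label{lem:absorb}
Let $\gamma$ be open and $\xi<\gamma$, and suppose that all quotients between stages below $\gamma$ are pliable. In $V[G_\xi]$, let $\B$ be a limit of $\langle\PP_\zeta/G_\xi:\xi\le\zeta<\gamma\rangle$ that has a dense subset of size at most $2^{\chi_\gamma}$ and is pliable over each of these stages. Then $\B$ is isomorphic to $\PP_\gamma/G_\xi$ below some nonzero element, by an isomorphism that respects the homomorphisms.
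\end{lemma}

\begin{proof}
Let $p\in G_\xi$ force that $\dot\B$ has these properties. The completion of $\PP_\xi*\dot\B$ below $p$ is admissible. Its pliability over the stages below $\xi$ follows from Corollary \ref{cor:twostep}. So it is one of the summands of $\PP_\gamma$.
\end{proof}

\begin{lemma}\label{lem:model}
For $\xi<\gamma<\kappa$, $\PP_\xi$ is a complete subalgebra of $\PP_\gamma$, and $\PP_\gamma/G_\xi$ is pliable. For inaccessible $\lambda\le\kappa$, $\PP_\lambda$ is $\lambda$-c.c., has size $\lambda$, adds no reals, and forces $\lambda=\omega_2$.
\end{lemma}

\begin{proof}
We use induction on $\gamma$. Successor stages are covered by Lemma \ref{lem:basic} and Corollary \ref{cor:twostep}. Note that $\omega_2^{V[G_\xi]}$ increases strictly with $\xi$.

Let $\lambda$ be inaccessible. The earlier algebras have size less than $\lambda$, and direct limits are taken on a stationary subset of $\lambda$. So $\PP_\lambda$ is $\lambda$-c.c.\ and is the union of the earlier algebras. It follows that $\PP_\lambda$ adds no reals and forces $\lambda=\omega_2$. For $\lambda<\kappa$, pliability follows from Lemma \ref{lem:inacc}, applied in $V[G_\xi]$.

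Let $\gamma$ be any other limit ordinal. Then $\cf(\gamma)\le\omega_1$ in $V[G_\xi]$ for all sufficiently large $\xi<\gamma$. Work in any $V[G_\xi]$ where this holds. If $\cf(\gamma)=\omega$, the inverse limit is the limit of a filtered iteration of length $\omega$ with trivial filters. So it is pliable by Theorem \ref{thm:filtered}, and likewise over every later stage.

Suppose that $\cf(\gamma)=\omega_1$. We show that the direct limit is pliable. Let $\langle\gamma_\nu:\nu<\omega_1\rangle$ be continuous and cofinal in $\gamma$, with $\gamma_0=\xi$. Let $\Sigma$ be a large set that fixes this sequence, the chain, and names for parameters for the quotients, and let $g$ be generic over $N$. Choose $0=\nu_0<\nu_1<\cdots$ cofinal in $\alpha=\omega_1^N$. Let $g^n$ and $G^n$ be the parts of the generic filters corresponding to $\gamma_{\nu_n}$.

By Corollary \ref{cor:twostep} and Lemma \ref{lem:large}(2), we can choose nonzero $b_n\in\PP_{\gamma_{\nu_n}}/G_\xi$, each the projection of the next, and names $\dot u_n$ for increasing sequences of length $n$, such that $b_n$ forces that the members of $\Sigma[g^n,G^n]$ extending $\dot u_n$ form a large set. The ordinal $\gamma_\alpha$ has countable cofinality in $V[G_\xi]$, so it is open. By Lemma \ref{lem:absorb}, the inverse limit occurs in $\PP_{\gamma_\alpha}/G_\xi$. Hence the $b_n$ have a nonzero lower bound there. As $g$ is generated by the $g^n$, this bound forces that the $\dot u_n$ determine a member of $\Sigma[g,G]$.

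If $\gamma$ has cofinality $\omega_1$ in $V$, the last argument applies to every $\xi<\gamma$ and finishes the step. If $\gamma$ is open, choose one large enough $\xi$, and follow $\PP_\xi$ by the inverse or the direct limit according to the cofinality of $\gamma$ in $V[G_\xi]$. This is an admissible limit whose homomorphisms are injective. So the diagonal maps into $\PP_\gamma$ are injective. The quotients of $\PP_\gamma$ are lottery sums of pliable algebras.
\end{proof}

We will place filtered iterations along closed sets of stages. The following lemma is a variant of a standard argument about fat stationary sets (see \cite{AS}).

\begin{lemma}\label{lem:closed}
Work in $V[G_\xi]$, where $0<\xi<\kappa$. Let $C\subseteq\kappa$ be club, $\eta<\omega_2$ and $\xi\le\delta<\kappa$. There is an increasing continuous sequence $\langle\gamma_\nu:\nu\le\eta\rangle$ with $\gamma_0=\delta$, whose successor terms are inaccessible members of $C$ and whose limit terms are open.
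\end{lemma}

\begin{proof}
The limit terms have cofinality at most $\omega_1$ in $V[G_\xi]$, so they cannot be inaccessible in $V$. Thus we need only avoid $V$-cofinality $\omega_1$. We use induction on $\eta$. The successor step holds because $\kappa$ is Mahlo.

Let $\eta$ be a limit, and let $\langle\eta_i:i<\theta\rangle$ be continuous and cofinal in $\eta$, where $\eta_0=0$ and $\theta\in\{\omega,\omega_1\}$. Let $C'$ be the club of all $\delta'$ such that sequences of every smaller length, with any starting point in $[\xi,\delta')$, can be found below $\delta'$. Choose a limit point $\delta^*>\delta$ of $C'$ whose $V$-cofinality is $\omega$ if $\theta=\omega$, and $\omega_2^V$ if $\theta=\omega_1$. In $V[G_\xi]$ it has cofinality $\theta$. Let $\langle\delta_i:i<\theta\rangle$ be continuous and cofinal in $\delta^*$, with all terms in $C'$ and above $\delta$.

Use the induction hypothesis to place the terms with indices in $(\eta_i,\eta_{i+1}]$ inside the interval $(\delta_i,\delta_{i+1})$. The remaining limit terms are $\delta^*$ and the $\delta_i$ for limit $i<\theta$. The latter have countable cofinality in $V[G_\xi]$, so none of these terms has $V$-cofinality $\omega_1$.
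\end{proof}

\begin{definition}
Let $\vec X=\langle X_z:z<\omega_2\rangle$ be a sequence of bounded subsets of $\omega_2$. A set $R\subseteq\omega_2$ of size $\aleph_1$ is \emph{covered} if every unbounded $Z\subseteq\omega_2$ has a countable subset $Z_0$ such that $R\setminus\bigcup_{z\in Z_0}X_z$ is countable.
\end{definition}

So $R$ fails to be covered exactly when there is an unbounded $Z$ such that any countably many of the sets $R\setminus X_z$, for $z\in Z$, have uncountable intersection. If $R$ is covered and $R'\subseteq R$ is uncountable, then $R'\cap X_z$ is uncountable for all sufficiently large $z$.

Let $G$ be $\PP_\kappa$-generic. By Lemma \ref{lem:model}, $V[G]$ has no new reals and satisfies $\GCH$ and $\kappa=\omega_2$. The next theorem is the only further property of $V[G]$ that we need.

\begin{theorem}\label{thm:intervals}
In $V[G]$, let $\vec X$ be as above and let $\eta<\omega_2$. There is an increasing sequence of disjoint nonempty intervals $J_\nu=[\beta_\nu,\lambda_\nu)$, for $\nu<\eta$, where each $\lambda_\nu>\eta$ is inaccessible in $V$, with the following properties. We write $W_\nu=V[G_{\lambda_\nu}]$ and $M_\nu=H(\omega_2)^{W_\nu}$.
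\begin{enumerate}
\item $\vec X\restriction\lambda_\nu\in W_\nu$, and $M_\nu$ is an elementary submodel of $(H(\omega_2),\in,\vec X)$.
\item $M_\nu$ is closed under countable sequences and contains $\langle J_\iota:\iota<\nu\rangle$.
\item Suppose that $R\in M_\mu$ is covered in $W_\nu$, with respect to $\vec X\restriction\lambda_\nu$, for every $\nu>\mu$. If $y\subseteq\bigcup_{\nu>\mu}J_\nu$ is countable and has at most one point in each $J_\nu$, then $R\cap\bigcap_{x\in y}X_x$ is uncountable.
\end{enumerate}
\end{theorem}

\begin{proof}
We may assume that $\eta$ is a limit ordinal. It is then enough to produce intervals indexed by the successor ordinals below $\eta$. We argue by density. Fix a name for $\vec X$ and a nonzero element of $\PP_\kappa$. Choose $\xi>\eta$ such that this element lies in $\PP_\xi$, and work in an extension $W=V[G_\xi]$ whose generic filter contains it. In $W$ we have $\eta<\omega_2$.

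By the $\kappa$-chain condition, there is a club $C\subseteq\kappa$ such that (1) is forced for every inaccessible $\lambda\in C$, with $\vec X\restriction\lambda$ given by a fixed $\PP_\lambda$-name. Take $\langle\gamma_\nu:\nu\le\eta\rangle$ from Lemma \ref{lem:closed} with $\gamma_0=\xi$. Write $W_\nu=V[G_{\gamma_\nu}]$ for all $\nu$, and let $\lambda_\nu=\gamma_\nu$ for successor $\nu$. For such $\nu$, stage $\lambda_\nu$ adds a surjection $e_\nu\colon\omega_1\to\lambda_\nu$. Let $F_\nu$ be the filter on $\PP_{\gamma_{\nu+1}}/G_{\gamma_\nu}$ generated by the values $\bv{e_\nu(0)>\beta}$ for $\beta<\lambda_\nu$. It is proper and closed under infima of $\aleph_1$ elements in $W_\nu$. For the other $\nu$, let $F_\nu=\{1\}$.

By recursion we find nonzero $r_\nu\in\PP_{\gamma_\nu}/G_\xi$ such that the restrictions $\B_\nu$ of $\PP_{\gamma_\nu}/G_\xi$ to $r_\nu$ form a filtered iteration with these filters. Let $r_0=1$ and $r_{\nu+1}=r_\nu$. At a limit $\nu$, form the limit $\B_\nu$ prescribed in Section \ref{sec:filtered}. By Theorem \ref{thm:filtered} and Corollary \ref{cor:twostep}, it is pliable over every stage from $\xi$ up to $\gamma_\nu$. Since $\gamma_\nu$ is open, Lemma \ref{lem:absorb} provides $r_\nu$. We show that the theorem holds whenever $G$ contains $r_\eta$.

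Let $\nu$ be a successor and work in $W_\nu$. Consider the uncountable sets of the form $R\cap\bigcap_{x\in y}X_x$, where $R\in M_\mu$ for some successor $\mu<\nu$, $R$ is covered in $W_\nu$, and $y\subseteq\gamma_{\nu-1}$ is countable. There are at most $\aleph_1$ of them. So there is a least $\delta_\nu$ with $\gamma_{\nu-1}<\delta_\nu<\lambda_\nu$ such that each of them meets $X_z$ in an uncountable set whenever $\delta_\nu\le z<\lambda_\nu$. Let
\[\beta_\nu=\max(\delta_\nu,e_\nu(0)).\]

The definition of $\beta_\iota$ is uniform in $G_{\gamma_{\iota+1}}$, so $\langle J_\iota:\iota<\nu\rangle\in M_\nu$. Stage $\lambda_\nu$ is countably closed and makes $M_\nu$ have size $\aleph_1$, and no reals are added later. This gives (2).

For (3), let $R$ and $y$ be given. Write $y=\{x_\iota:\iota\in I\}$ with $x_\iota\in J_\iota$, and choose $\zeta_\iota<\omega_1$ with $x_\iota=e_\iota(\zeta_\iota)$. Since no reals are added, $\langle\zeta_\iota:\iota\in I\rangle\in W$. So $x_\iota$ is the value of the name
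\[\dot x_\iota=\max(\dot e_\iota(0),\dot e_\iota(\zeta_\iota)),\]
and the sequence of these names is in $W$. For $\mu\le\nu\le\eta$, let $R_\nu=R\cap\bigcap_{\iota\in I\cap\nu}X_{x_\iota}$, which belongs to $W_\nu$. We show by induction that $R_\nu$ is uncountable. The step from $\nu$ to $\nu+1$ follows from the choice of $\delta_\nu$.

Suppose that $\nu$ is a limit and that $R_\nu$ is a countable set $s$. Then $s\in W_\mu$. Choose a condition $p\in\B_\nu$ in the generic filter which, over $W_\mu$, forces both that $R\cap\bigcap_{\iota\in I\cap\nu}X_{\dot x_\iota}=s$ and that $R$ is covered in $W_\iota$ for all $\iota\in I\cap\nu$. It is pure from some $\mu'$ with $\mu\le\mu'<\nu$. Work in $W_{\mu'}$, where $p$ is positive in the quotient iteration. By the induction hypothesis, we can list $R_{\mu'}$ without repetitions as $\langle w_\alpha:\alpha<\omega_1\rangle$. For $\mu'\le\iota<\nu$, let $\dot Y_\iota$ name the set $\{\alpha:w_\alpha\in X_{\dot x_\iota}\}$ if $\iota\in I$ and $R$ is covered in $W_\iota$, and let it name $\omega_1$ otherwise.

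This is a covering sequence. Indeed, in the nontrivial case let $q$ meet every member of $F_\iota$. The set $Z$ of all $z$ with $q\wedge\bv{\dot x_\iota=z}\ne0$ is unbounded in $\lambda_\iota$. Take a countable $Z_0\subseteq Z$ such that $R\setminus\bigcup_{z\in Z_0}X_z$ is countable, and let $Q=\{q\wedge\bv{\dot x_\iota=z}:z\in Z_0\}$.

By Proposition \ref{prop:covering}, there is $\alpha$ with $w_\alpha\notin s$ such that some extension of $p$ forces $w_\alpha\in X_{\dot x_\iota}$ for all $\iota\in I\cap[\mu',\nu)$. As $w_\alpha\in R_{\mu'}$, this contradicts the choice of $p$.
\end{proof}

\section{The Main Theorem}\label{sec:main}

We now derive the partition relations. The first lemma is the usual step in the elementary submodel proof of the Erd\H{o}s--Rado theorem (compare \cite[Theorem 2.3]{BHT}).

\begin{lemma}\label{lem:ER}
Let $M$ be an elementary submodel of an expansion of $(H(\omega_2),\in)$, with $\omega_1<\lambda=M\cap\omega_2\in\omega_2$. Let $A\subseteq\omega_2$ be definable with parameters from $M$, and let $z\in A\setminus\lambda$.
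\begin{enumerate}
\item $A\cap\lambda$ is cofinal in $\lambda$.
\item If $c\colon[\omega_2]^2\to2$ is definable with parameters from $M$ and has no $1$-homogeneous set of size $\aleph_2$, then $c(x,z)=0$ for cofinally many $x\in A\cap\lambda$.
\end{enumerate}
\end{lemma}

\begin{proof}
Item (1) holds by elementarity. If (2) fails, then after removing an initial segment of $A$ we have $c(x,z)=1$ for all $x\in A\cap\lambda$. Every bounded $s\subseteq A$ in $M$ is contained in $\lambda$. So some element of $A$ above $s$, namely $z$, is joined to all of $s$ in color $1$. By elementarity, every bounded $s\subseteq A$ has such an element of $A$ above it. A recursion now produces a $1$-homogeneous set of size $\aleph_2$.
\end{proof}

The second lemma is a version of an argument of Galvin (see \cite{BHM}), which also underlies the applications of Laver's ideal.

\begin{lemma}\label{lem:galvin}
Assume $\CH$. Let $R\subseteq\omega_2$ have size $\aleph_1$, and let $\langle Y_z:z<\omega_2\rangle$ be subsets of $R$, any countably many of which have uncountable intersection.
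\begin{enumerate}
\item For each $\eta<\omega_2$ there is $B$ of type $\eta$ such that $\bigcap_{z\in B}Y_z$ is uncountable.
\item If $c\colon[\omega_2]^2\to2$ has no $1$-homogeneous set of size $\aleph_2$, there is a $0$-homogeneous $B$ of type $\omega_1+1$ such that $\bigcap_{z\in B}Y_z$ is uncountable.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1), we may assume that $\eta\ge\omega_1$. Take an $\in$-increasing chain $\langle M_\nu:\nu<\eta\rangle$ of elementary submodels of $(H(\omega_2),\in,R,\vec Y)$ that have size $\aleph_1$ and are closed under countable sequences. Choose them so that the set $J_\nu$ of ordinals that first appear in $M_\nu$ is nonempty. Fix $z<\omega_2$ above all the $J_\nu$, and list $\eta$ as $\langle\nu_i:i<\omega_1\rangle$ without repetitions.

At step $i<\omega_1$, choose a new element $w_i$ of $Y_z\cap\bigcap_{j<i}Y_{x_j}$. Then use Lemma \ref{lem:ER}(1) to choose $x_i\in J_{\nu_i}$ with $\{w_j:j\le i\}\subseteq Y_{x_i}$. In the end $w_i\in Y_{x_j}$ for all $i$ and $j$, so $B=\{x_i:i<\omega_1\}$ works.

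For (2), add $c$ to the structure and use a single model. Choose the $x_i$ increasing, and use Lemma \ref{lem:ER}(2) to arrange in addition that $c(x_j,x_i)=c(x_i,z)=0$ for $j<i$. Let $B=\{x_i:i<\omega_1\}\cup\{z\}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:upper}]
Work in the model $V[G]$ of Section \ref{sec:model}, and fix $\eta$ with $\omega_1\le\eta<\omega_2$.

\emph{The polarized relation.} Given $d\colon\omega_2\times\omega_1\to2$, let $X_z=\{\alpha<\omega_1:d(z,\alpha)=1\}$. Apply Theorem \ref{thm:intervals} with length $\eta+1$, and let $R=\omega_1\in M_0$.

Suppose that $R$ is not covered in some $W_\nu$, and let $Z$ witness this. Apply Lemma \ref{lem:galvin}(1) in $W_\nu$ to the sets $\omega_1\setminus X_z$ for $z\in Z$. Since $\eta<\lambda_\nu=\omega_2^{W_\nu}$, we obtain the required rectangle in color $0$.

Otherwise, fix $z\in J_\eta$. Repeat the recursion from the proof of Lemma \ref{lem:galvin}(1) with the sets $X_x$, using the models $M_\nu$ and the intervals $J_\nu$ for $0<\nu<\eta$. At each step, $z$ and the points chosen so far lie in distinct intervals. So Theorem \ref{thm:intervals}(3) provides the next $w_i$. We obtain the required rectangle in color $1$.

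\emph{The ordinary relation.} Suppose that $c\colon[\omega_2]^2\to2$ has no $0$-homogeneous set of type $\omega_1\cdot2+1$ and no $1$-homogeneous set of type $\eta$. Let $X_z=\{x<z:c(x,z)=1\}$. Apply Theorem \ref{thm:intervals} with length $\omega_1\cdot\eta+2$.

\begin{claim}
If $R\in M_\mu$ is $0$-homogeneous of type $\omega_1$, then $R$ is covered in $W_\nu$ for every $\nu>\mu$.
\end{claim}

\begin{proof}
Otherwise, work in $W_\nu$ and let $Z$ be a witness that lies above $R$. Since $\eta<\lambda_\nu$, there is no $1$-homogeneous set of size $\aleph_2$ in $W_\nu$. Apply Lemma \ref{lem:galvin}(2) to $c\restriction[Z]^2$ and the sets $Y_z=R\setminus X_z$, and let $B\subseteq Z$ be the result. Then $B\cup\bigcap_{z\in B}Y_z$ is $0$-homogeneous of type $\omega_1\cdot2+1$.
\end{proof}

Fix $z\in J_{\omega_1\cdot\eta+1}$. For $\xi<\eta$, let $K_\xi=\{\nu:\omega_1\cdot\xi<\nu<\omega_1\cdot(\xi+1)\}$. Following an enumeration of $\eta$ in type $\omega_1$, we choose points $x_\xi\in\bigcup_{\nu\in K_\xi}J_\nu$ which together with $z$ form a $1$-homogeneous set.

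Consider the step for $\xi$. Let $y^-$ and $y^+$ be the countable sets of points already chosen whose indices are below and above $\xi$, respectively. The set $A=\{x:y^-\subseteq X_x\}$ contains $z$, and it is definable from $y^-$, which belongs to $M_\nu$ for all $\nu\in K_\xi$. By Lemma \ref{lem:ER}(2), we can recursively choose $w_\nu\in A\cap J_\nu$, for $\nu\in K_\xi$, such that $c(w_\nu,z)=0$ and $c(w_\iota,w_\nu)=0$ for all earlier $\iota\in K_\xi$. Thus there is a $0$-homogeneous set $R\subseteq A$ that consists of one point from each $J_\nu$ with $\nu\in K_\xi$. By elementarity and Theorem \ref{thm:intervals}(2), there is such an $R$ in $M_\mu$, where $\mu=\omega_1\cdot(\xi+1)$.

The points of $y^+\cup\{z\}$ lie in distinct intervals with indices above $\mu$. By the Claim and Theorem \ref{thm:intervals}(3), we can choose
\[x_\xi\in R\cap\bigcap_{x\in y^+\cup\{z\}}X_x.\]
Since $x_\xi\in A$, this point is joined in color $1$ to $z$ and to all the points chosen before. In the end $\{x_\xi:\xi<\eta\}$ is $1$-homogeneous of type $\eta$, a contradiction.
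\end{proof}

If there is a Mahlo cardinal, then $L$ satisfies the hypotheses of Theorem \ref{thm:upper}. So Theorems \ref{thm:upper} and \ref{thm:lower} together answer Question \ref{q:main}.

\section{Open Questions}\label{sec:questions}

The proof of Theorem \ref{thm:lower} needs infinitely many blocks of type $\omega$, in order to find one block that is bounded inside a suitable countable model. It does not apply to a single block.

\begin{question}
Does $\omega_2\to(\omega_1+\omega)^2_2$ imply that $\omega_2$ is Mahlo in $L$?
\end{question}

In the proof of the last Claim, only the Erd\H{o}s--Rado argument is available inside $W_\nu$. This is why we reach $\omega_1\cdot2+1$ and not the bound of Foreman and Hajnal.

\begin{question}
What is the consistency strength of $\omega_2\to(\omega_1^2+1)^2_2$? Does it imply that $0^\#$ exists?
\end{question}

Finally, the alternative between the covering property and large intersections uses that there are exactly two colors.

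\begin{question}
Is the three-color version of $\pol{\omega_1}$, together with $\CH$, consistent relative to a Mahlo cardinal?
\end{question}

\end{document}
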